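\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{examp}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\sn}{\par\smallskip\noindent}
\newcommand{\pars}{\par\smallskip}
\newcommand{\parm}{\par\medskip}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb{G}_m}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Hom}{Hom}

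\begin{document}

\title[The Brauer dimension of $p$-adic surfaces]{Function fields of $p$-adic surfaces have finite
Brauer dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for an odd prime $p$, the index of every Brauer class over the function field of a surface
over a $p$-adic field divides the sixth power of its period. Bounds of this kind were known for periods
prime to $p$. We supply the $p$-primary part, over every complete discretely valued base field of mixed
characteristic whose residue field has finite $p$-rank $n$. For odd $p$ we also obtain the optimal exponents
$n+2$ for function fields of curves and $n+1$ for the base field itself; the latter was conjectured by
Bhaskhar and Haase. The proofs replace Albert's purely inseparable splitting field by a Kummer extension that
imitates it modulo $p$.
\end{abstract}

\maketitle

%
%
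\section{Introduction}
Antieau, Auel, Ingalls, Krashen and Lieblich prove in \cite{AAIKL} that if $F$ is the function field of a
surface over a finite extension of $\Q_p$, then
\begin{equation}                         \label{tame}
\ind\alpha\mid(\per\alpha)^5\quad\mbox{for all $\alpha\in\Br F$ of period prime to $p$,}
\end{equation}
and that the exponent $4$ suffices for periods prime to $6p$. Here the {\bf period} $\per\alpha$ is the order
of $\alpha$ in the Brauer group, and the {\bf index} $\ind\alpha$ is the degree of the division algebra that
represents it. The {\bf Brauer dimension} of $F$ is the least $e$ such that $\ind\alpha\mid(\per\alpha)^e$ for
all classes $\alpha$ over all finite extensions of $F$. If only classes of $p$-power period are considered, one
obtains the {\bf Brauer $p$-dimension}.

The period-index conjecture predicts that these fields have Brauer dimension $3$. Because of the $p$-primary
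classes, (\ref{tame}) does not show that it is finite. For $p=2$, finiteness follows from Leep's computation of
the $u$-invariant \cite{Le}. For odd $p$, to our knowledge no bound was known for the index of classes of period
$p$, even over $\Q_p(x,y)$. In Section~\ref{sectpf2} we will prove:

\begin{theorem}                          \label{MTpadic}
Take the function field $F$ of a surface over a finite extension of $\Q_p$. Then the Brauer dimension of $F$ is
finite. It is at most $6$ if $p$ is odd, and at most $7$ if $p=2$.
\end{theorem}

Our treatment of the $p$-primary part does not require a finite residue field. Throughout the paper, $(K,v)$ is
a complete discretely valued field of characteristic $0$, with valuation ring $\cO$, uniformizer $\pi$, and
residue field $k$ of characteristic $p>0$. We assume that $[k:k^p]=p^n$ is finite; $n$ is called the
{\bf $p$-rank} of $k$. Further, $F|K$ is a finitely generated extension of transcendence degree $d$.

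\begin{theorem}                          \label{MTsurf}
If $d=2$, then the Brauer $p$-dimension of $F$ is at most $n+6$ for odd $p$, and at most $2n+12$ for $p=2$.
\end{theorem}

The cases $d=0$ and $d=1$ were studied by Parimala and Suresh \cite{PS}, who obtained the bounds $2n$ (for
$n\geq1$) and $2n+2$, respectively. Bhaskhar and Haase \cite{BH} lowered the first bound to $n+1$ for $n\leq3$,
and conjectured that the Brauer $p$-dimension of $K$ always lies between $n$ and $n+1$. The lower bound in this
conjecture was proved by Chipchakov \cite{Ch}. In Section~\ref{sectpf1} we will show:

\begin{theorem}                          \label{MTlow}
If $p$ is odd and $d\leq1$, then the Brauer $p$-dimension of $F$ is at most $n+d+1$.
\end{theorem}

\begin{corollary}
The conjecture of Bhaskhar and Haase holds for all odd $p$.
\end{corollary}

The bound in Theorem~\ref{MTlow} is attained for every $n$; see Example~\ref{sharp}. It is the bound that holds
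when $K$ has characteristic $p$. In that case the purely inseparable extension $F^{1/p}|F$ has degree
$p^{n+d+1}$, and by a theorem of Albert it splits all classes of period $p$ (see \cite[Chapter~9]{GS}).

\pars
We carry Albert's argument over to mixed characteristic in a way that resembles an idea of Kuhlmann \cite{Ku}. He turns
purely inseparable extensions of degree $p$ into Galois extensions by adding to the minimal polynomial a term
whose value is too large to affect the approximation of the generator from the ground field. In mixed
characteristic he lets Kummer extensions take the role of the purely inseparable ones. The additional terms are
then the middle terms of a binomial expansion, and they are negligible for approximations below the threshold
$\frac{vp}{p}$.

We approximate all $p$-th roots at once. After adjoining the $p$-th roots of finitely many local coordinates,
the $p$-th root $\eta$ of {\it every} unit has an approximation $z$ with $v(\eta-z)\geq\frac{vp}{p}$. This does
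not force $\eta$ into the extension, for which one would have to pass the larger threshold $\frac{vp}{p-1}$.
However, a symbol has two entries, and their errors multiply. Since
\begin{equation}                         \label{thresh}
2\cdot\frac{vp}{p}\> >\>\frac{vp}{p-1}\qquad\mbox{for $p>2$,}
\end{equation}
the symbols do become trivial. This is Proposition~\ref{local}. Roots of a lifted $p$-basis were already used as
splitting fields in \cite{PS}, but there most of them are $p^2$-th roots.

For curves, patching now yields Theorem~\ref{MTlow}. For surfaces, two more steps are needed. First we find
$n+5$ functions that provide local coordinates at all points of the closed fibre of a model simultaneously
(Proposition~\ref{radicands}). Then we show that a class of period $p$ on a regular model which is trivial at all
points of the closed fibre has index $p$ (Proposition~\ref{unram}). The plan of first splitting the ramification
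goes back to Saltman \cite{Sa} and is also that of \cite{AAIKL}. In the first step we use a combinatorial device
of Pirutka \cite{Pi}, refined in \cite{AAIKL}. In the second we use the elementary transformations of de Jong
\cite{dJ}, the twisted sheaves of Lieblich \cite{Li}, and descent for twisted $K$-theory, which was applied to
the index by Antieau \cite{An}.

\pars
We do not reach the conjectured exponent $3$, and (\ref{thresh}) becomes an equality for $p=2$. So there remain
the following
\sn
{\bf Open questions:} Does the bound $n+d+1$ also hold for $d=2$? Does Theorem~\ref{MTlow} hold for $p=2$?

\parm
The standard facts about central simple algebras and Brauer groups that we use can be found in \cite{CTS,GS}.

%
%
\section{Preliminaries}

%
%
\subsection{Some reductions}
Period and index have the same prime divisors, and for a finite extension $F'|F$,
\begin{equation}                         \label{deg}
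\ind\alpha\>\mid\>[F':F]\cdot\ind\alpha_{F'}\>.
\end{equation}
We will mostly work under the following assumption:
\sn
{\bf (A)} the field $k$ is infinite, $K$ contains a primitive $p$-th root of unity, and if $p=2$, then
$\sqrt2\in K$.
\sn
Note that (A) implies that $p\in\pi^2\cO$.

\begin{lemma}                            \label{red}
Fix $p$, $n$, $d$ and $e$. Assume that $\ind\alpha\mid p^e$ whenever $K$ satisfies {\rm (A)} and
$\alpha\in\Br F$ has period $p$. Then for all $K$ and $F$ with these invariants, the Brauer $p$-dimension of $F$
is at most $e$ if $p$ is odd, and at most $e+1$ if $p=2$.
\end{lemma}
\begin{proof}
Denote the asserted bound by $e'$, and first take $\alpha$ of period $p$. Finite extensions of $K$ do not change
$n$. Adjoining a primitive $p$-th root of unity does not change $\ind\alpha$, and adjoining $\sqrt2$ when $p=2$
divides it by at most $2$. After doing so, we replace $K$ by its relative algebraic closure in $F$.

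If $k$ is finite, choose a prime $\ell\ne p$. Let $K_1$ be the union of the unramified extensions of $K$ of
$\ell$-power degree, $K_2$ its completion, and $F_i$ the quotient field of $F\otimes_KK_i$. The residue field of
$K_2$ is infinite and perfect. By (\ref{deg}), the index does not change from $F$ to $F_1$. As $K_1$ is a
henselian discretely valued field of characteristic $0$, it is existentially closed in $K_2$ by \cite{Gr}, so
$K_2$ embeds over $K_1$ in an ultrapower $K_1^*$. In the corresponding ultrapower $F_1^*$, the fields $K_1^*$
and $F_1$ are linearly disjoint over $K_1$. Hence $F_2$ embeds over $F_1$ in $F_1^*$. A division algebra remains
one over an ultrapower, so the index does not change from $F_1$ to $F_2$ either. This proves that
$\ind\alpha\mid p^{e'}$.

If $\alpha$ has period $p^m$, then $p^{m-1}\alpha$ is split by an extension of degree dividing $p^{e'}$, over
which the period of $\alpha$ divides $p^{m-1}$. The assertion follows from (\ref{deg}) by induction on $m$.
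\end{proof}

%
%
\subsection{Regular models}                              \label{sectmod}
A {\bf model} of $F$ is an integral projective $\cO$-scheme $X$ with function field $F$. We write $X_j$ for the
closed subscheme defined by $\pi^{j+1}$, so $X_0$ is the closed fibre. The residue field of a point $x$ is
denoted by $\kappa(x)$.

Assume that $d\leq2$. For every model $X$ and every proper closed subset $Z$ there is a regular model $X'\to X$
on which the preimage of $Z$ is a divisor with simple normal crossings. For $d=2$ this rests on the resolution
theorem of Cossart and Piltant \cite{CP}; for the projective version stated here, see
\cite[Proposition~2.14]{BMP}.

Under (A) we fix a primitive $p$-th root of unity and write $(a,b)$ for the class of the symbol algebra of degree
$p$ with entries $a,b$.

\begin{lemma}                            \label{model}
Assume {\rm (A)} and $d\leq2$, and take $\alpha\in\Br F$ with $p\alpha=0$. There are a regular model $X$ and a
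simple normal crossings divisor $D$ whose support contains $X_0$, such that $\alpha$ is a sum of symbols whose
entries are units on $X\setminus D$. If $d=2$, we can assume that $D=D_1+D_2+D_3$, where each $D_j$ is a sum of
pairwise disjoint components of $D$.
\end{lemma}
\begin{proof}
By the Merkurjev-Suslin theorem, $\alpha$ is a sum of symbols. We apply resolution to a proper closed subset of a
model which contains the closed fibre and outside of which all entries are units. If $d=2$, we then blow up the
points that lie on three components of $D$. The strict transforms of the curves in which two components meet are
now pairwise disjoint, and we blow them up too. On the resulting model, let $D_1$ consist of the strict transforms
of the original components, $D_2$ of the components arising from the curves, and $D_3$ of those arising from the
points.
\end{proof}

Take a regular model $Y$ of $F$. The group $\Br Y=H^2_{\mbox{\scriptsize\'et}}(Y,\Gm)$ embeds in $\Br F$, and by
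Gabber's theorem its elements are represented by Azumaya algebras (see \cite[Chapter~4]{CTS}). By purity
\cite{Ce}, due to Gabber in dimension $3$, it consists of the classes that lie in $\Br\cO_{Y,y}$ for all points
$y$ of codimension $1$. A class lies in $\Br\cO_{Y,y}$ for such a point if it vanishes over the quotient field of
the henselization $\cO_{Y,y}^h$, because the obstruction group $H^3_y(\cO_{Y,y},\Gm)$ does not change under
henselization.

For curves we will use the following theorem of Harbater, Hartmann and Krashen, which is
\cite[Theorem~5.1]{HHK1} combined with \cite[Proposition~5.8]{HHK2}. It has no hypothesis on the period.

\begin{theorem}                          \label{patch}
Assume that $d=1$, and take a regular model $X$ and $\alpha\in\Br F$. For $x\in X_0$, let $F_x$ be the quotient
field of the completion of $\cO_{X,x}$. Then $\ind\alpha$ is the least common multiple of the numbers
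$\ind\alpha_{F_x}$, where $x$ runs through all points of $X_0$, closed or not.
\end{theorem}

%
%
\subsection{Differentials and $p$-th powers modulo $p$}
Assume (A) and take a regular model $X$. The ring $\cO/p\cO$ is a truncated polynomial ring over $k$. Hence this
ring, and every algebra essentially of finite type over it, is finite over its subring of $p$-th powers. In
particular, the restriction to $X_0$ of the sheaf $\Omega_{X/\Z}$ of absolute differentials is coherent. Its fibre
at $x\in X_0$ will be denoted by $\Omega(x)$.

\begin{lemma}                            \label{diff}
Take $x\in X_0$ and set $R=\cO_{X,x}$.
\sn
1) The differentials of a regular system of parameters of $R$ and of lifts of a $p$-basis of $\kappa(x)$ form a
basis of $\Omega(x)$. This basis has $n+d+1$ elements.
\sn
2) If the differentials of the elements of $U\subseteq R$ span $\Omega(x)$, then $U$ generates the ring $R/pR$
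over its subring of $p$-th powers.
\end{lemma}
\begin{proof}
1): Let $\fm$ be the maximal ideal of $R$. Since $p\in\fm^2$ and $\kappa(x)|\F_p$ is separable, the sequence
\[
0\>\to\>\fm/\fm^2\>\to\>\Omega(x)\>\to\>\Omega_{\kappa(x)/\F_p}\>\to\>0
\]
is exact, by \cite[Theorem~25.2]{Ma} applied to $R/pR$. If $\kappa(x)|k$ has transcendence degree $t$, then
$\kappa(x)$ has $p$-rank $n+t$, and $\dim R=d+1-t$.
\sn
2): Set $\bar R=R/pR$, and let $B$ be the subring generated by $U$ and the $p$-th powers. Then $\bar R$ is finite
over $B$, so $B$ is local, say with maximal ideal $\fm_B$. By our assumption and Nakayama's Lemma,
$\Omega_{\bar R/B}=0$. Therefore the local ring $\bar R/\fm_B\bar R$ is a separable field extension of $B/\fm_B$.
It is also purely inseparable, hence trivial. Using Nakayama's Lemma again, we find that $\bar R=B$.
\end{proof}

%
%
\subsection{Symbols of $1$-units in mixed characteristic}
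Assume (A). In order to treat all primes together, we set
\[
q:=p,\quad\delta:=p\quad\mbox{if $p$ is odd,}\qquad\qquad q:=4,\quad\delta:=2\sqrt2\quad\mbox{if $p=2$.}
\]
The computation in the following proof is the one behind the multiplicativity of the unit filtration in
\cite[Section~4]{BK}.

\begin{lemma}                            \label{symb}
Take a henselian local domain $R'\supseteq\cO$ in which $p$ is not invertible. If $a,b\in1+\delta R'$, then
$(a,b)=0$ over the quotient field of $R'$.
\end{lemma}
\begin{proof}
For odd $p$ we have that $(1+pZ)^p=1+p^2(Z+pG(Z))$ with $G\in\Z[Z]$, and for $p=2$ we have that
$(1+4Z)^2=1+8(Z+2Z^2)$. So by Hensel's Lemma, every element of $1+\delta^2R'$ is a $p$-th power.

Write $a=1+y$ and $b=1+z$; we may assume that $y\ne0$. Then $1+yb=aw$, where $w=1+yz/a\in1+\delta^2R'$. The
Steinberg relation gives $(-y,a)=0$ and $(-yb,aw)=0$. As $w$ is a $p$-th power, we obtain:
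\[
0\>=\>(-yb,aw)\>=\>(-yb,a)\>=\>(b,a)\>=\>-(a,b)\>.\qedhere
\]
\end{proof}

%
%
\subsection{Twisted vector bundles}                              \label{secttw}
Take a regular model $Y$ and an Azumaya algebra $\cA$ on $Y$ with class $\beta$. Let $\mathcal Y\to Y$ be the
$\Gm$-gerbe of trivializations of $\cA$. A {\bf twisted sheaf} on a $Y$-scheme $T$ is a quasi-coherent sheaf of
weight $1$ on $\mathcal Y\times_YT$. We recall the following facts; see \cite[Section~3.1]{Li}.

There is a twisted vector bundle $W$ on $Y$ with $\mathcal End(W)=\cA$, and $E\mapsto\mathcal Hom(W,E)$ is an
equivalence from twisted sheaves to right $\cA$-modules. A twisted line bundle on $T$ exists if and only if
$\beta_T=0$, and the choice of one identifies twisted sheaves on $T$ with ordinary ones. If there is a twisted
vector bundle of rank $N$ on $Y$, then the index of $\beta$ over the function field divides $N$.

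If $E$ is a twisted vector bundle of rank $N$, then its endomorphisms of trace $0$ form an ordinary vector bundle
$\fsl(E)$, and $\det E$ is a line bundle of weight $N$. If $p\beta=0$, then there is a line bundle of weight $p$
on $\mathcal Y$. We will call a line bundle of any weight over $Y_0$ {\bf liftable} if it is the restriction of
a line bundle on $\mathcal Y$.

\pars
We also need two results about the Nisnevich topology. For a projective $k$-scheme $Z\subseteq Y_0$, we consider
the site of separated \'etale $Z$-schemes $T$ of finite type. Its stalks are taken at the henselizations of the
local rings of these schemes.

\begin{theorem}                          \label{nis}
1) Let ${\bf K}(T)$ be the $K$-theory space of the exact category of twisted vector bundles on $T$. Then
$T\mapsto{\bf K}(T)$ is a Nisnevich sheaf of spaces on $Z$.
\sn
2) If $\dim Z\leq m$, then every Nisnevich sheaf of spaces on $Z$ with $(m-1)$-connected stalks has a global
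section.
\end{theorem}

Part 1) is the descent theorem of Thomason and Trobaugh \cite{TT}, in its form for localizing invariants
\cite[Appendix~A]{CMNN}, applied to perfect complexes of $\cA$-modules. As $T$ is quasi-projective, these have the
same $K$-theory space as the twisted vector bundles. Part 2) says that the Nisnevich topos has homotopy dimension
at most $m$; see \cite[Theorem~3.18]{CM}.

%
%
\section{The case of transcendence degree at most $1$}

%
%
\subsection{A basic Kummer extension}
In this subsection $d$ is arbitrary. Assume (A), and take a regular model $X$ and a simple normal crossings divisor
$D$ on it. A {\bf frame} at $x\in X_0$ is a finite set of nonzero elements of $\cO_{X,x}$ whose differentials
span $\Omega(x)$, and which contains a local equation for each component of $D$ through $x$. By part 1) of
Lemma~\ref{diff}, there is always a frame with $n+d+1$ elements.

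The next proposition is our substitute for Albert's theorem.

\begin{proposition}                      \label{local}
Let $\alpha\in\Br F$ be a sum of symbols whose entries are units on $X\setminus D$. Take a frame $U$ at
$x\in X_0$, and a local domain $R'$ that contains $R=\cO_{X,x}$ and a $q$-th root of each element of $U$. Denote
the quotient field of $R'$ by $F'$.
\sn
1) If $p$ is invertible in $R'$, then $\alpha_{F'}$ comes from $\Br R'$.
\sn
2) If $R'$ is henselian and $p$ is not invertible in $R'$, then $\alpha_{F'}=0$.
\end{proposition}
\begin{proof}
Since $R$ is factorial, each unit on $X\setminus D$ is the product of a unit of $R$ and of integral powers of
elements of $U$. The latter are $p$-th powers in $F'$. Hence $\alpha_{F'}$ is a sum of symbols with entries in
$R^\times$. This proves 1).

For 2), take $w\in R^\times$. By part 2) of Lemma~\ref{diff}, $w$ is congruent modulo $pR$ to a finite sum
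$\sum c_\mu^p\,\mu$, where $c_\mu\in R$ and the $\mu$ are monomials in the elements of $U$. The given $q$-th roots
determine $p$-th roots of the elements of $U$; let $R_1\subseteq R'$ be the ring that these generate over $R$. With
$z=\sum c_\mu\,\mu^{1/p}\in R_1$, the binomial theorem yields
\begin{equation}                         \label{approx}
w\>=\>z^p+pc\quad\mbox{ for some } c\in R_1\>.
\end{equation}
So for odd $p$, $w$ is a $p$-th power modulo $\delta R'$.

The same holds for $p=2$. Indeed, the elements of $R'$ that are squares modulo $2R'$ form a subring. It contains
$R$, since (\ref{approx}) holds for all $w\in R$, and it contains the chosen square roots, since $q=4$. Hence it
contains $R_1$, and we can write $c=c_1^2+2c_2$ with $c_1,c_2\in R'$. Then
\[
w\>=\>(z+\sqrt2\,c_1)^2-2\sqrt2\,zc_1+4c_2\>\equiv\>(z+\sqrt2\,c_1)^2\mod\delta R'\>.
\]

As $w$ is a unit and $\delta$ lies in the maximal ideal of $R'$, it follows in both cases that $w$ is the product
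of a $p$-th power and an element of $1+\delta R'$. Now Lemma~\ref{symb} shows that $\alpha_{F'}=0$.
\end{proof}

%
%
\subsection{Proof of Theorem~\ref{MTlow}}                              \label{sectpf1}
Let $p$ be odd and $d\leq1$. By Lemma~\ref{red}, it suffices to prove:
\sn
{\it if {\rm (A)} holds and $\alpha\in\Br F$ has period $p$, then $\ind\alpha\mid p^{n+d+1}$.}
\sn
Choose $X$ and $D$ according to Lemma~\ref{model}. Take $x\in X_0$ and a frame $U$ at $x$ with $n+d+1$ elements.
Let $\hat R$ be the completion of $\cO_{X,x}$ and $F_x$ its quotient field. In an algebraic closure of $F_x$,
adjoin to $\hat R$ one $p$-th root of each element of $U$. The resulting domain $R'$ is finite over $\hat R$,
hence local and henselian. The degree of its quotient field over $F_x$ divides $p^{n+d+1}$, and by part 2) of
Proposition~\ref{local} this field splits $\alpha$. Thus
\[
\ind\alpha_{F_x}\>\mid\>p^{n+d+1}\>.
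\]
If $d=0$, then $F_x=F$ and we are done. If $d=1$, then the assertion follows from Theorem~\ref{patch}.

\begin{examp}                            \label{sharp}
The following standard example shows that the bound cannot be lowered. Set $r=n+d+1$ and take a perfect field
$k_0$ of characteristic $p$ with independent Galois characters $\chi_1,\ldots,\chi_r$ of order $p$. Let $K$ have
residue field $k_0((t_1))\ldots((t_n))$, and set $F=K(x_1,\ldots,x_d)$. The $\chi_i$ lift to unramified characters
of $K$. Denote the elements $t_1,\ldots,t_n,\pi,x_1,\ldots,x_d$ by $z_1,\ldots,z_r$, and let $\alpha$ be the sum
of the classes of the cyclic algebras $(\chi_i,z_i)$. Repeated application of the Nakayama-Witt index formula shows
that $\alpha$ has index $p^r$ over $K((x_1))\ldots((x_d))$, and hence over $F$.
\end{examp}

%
%
\section{The case of surfaces}
Throughout this section we assume that $d=2$. In the first two subsections we also assume (A).

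%
%
\subsection{A simultaneous choice of frames}
We set $r:=n+3$, which is the dimension of the spaces $\Omega(x)$, and $s:=r+2=n+5$.

\begin{proposition}                      \label{radicands}
Take $X$ and $D=D_1+D_2+D_3$ as in Lemma~\ref{model}. There are $f_1,\ldots,f_s\in F^\times$ such that the group
$\Gamma$ generated by them and by $(F^\times)^q$ contains a frame at every point of $X_0$.
\end{proposition}
\begin{proof}
For $1\leq i\leq s$ and $1\leq j\leq3$, set $a_{ij}=1$ if $i\in\{j,4,5\}$, and $a_{ij}=0$ otherwise. A nontrivial
$\F_p$-linear combination of one, two or three columns of this matrix has at least three, two or one nonzero
entries, respectively. Hence if $I\subseteq\{1,\ldots,s\}$ and $J\subseteq\{1,2,3\}$ satisfy $|I|+|J|\leq3$, then
the matrix $(a_{ij})_{i\notin I,\,j\in J}$ has rank $|J|$ modulo $p$. Consequently,
\begin{equation}                         \label{onto}
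(\Z/q\Z)^{\{1,\ldots,s\}\setminus I}\>\ni\>e\>\mapsto\>\Big(\sum_{i\notin I}e_ia_{ij}\Big)_{j\in J}\>\in\>
(\Z/q\Z)^J
\end{equation}
is onto. Its kernel is a free direct summand, of which we fix a basis $B_{I,J}$. This basis has $s-|I|-|J|$
elements, and they are linearly independent modulo $p$.

Choose a line bundle $\cL$ on $X$ such that all of the subsheaves
\[
\cM_i\>:=\>\cL^q\Big(-\sum_ja_{ij}D_j\Big)\>\subseteq\>\cL^q
\]
are very ample over $\cO$, and choose a nonzero rational section $\ell$ of $\cL$. We will take
$f_i=\sigma_i/\ell^q$ for suitable nonzero global sections $\sigma_i$ of $\cM_i$.

\pars
We first give a condition under which $\Gamma$ contains a frame at a given $x\in X_0$. Set $J=\{j\mid x\in D_j\}$;
this set is nonempty. Choose local equations $t_j$ of $D_j$ for $j\in J$, and a local generator $\ell_0$ of $\cL$.
Then $\sigma_i=h_i\prod_{j\in J}t_j^{a_{ij}}\,\ell_0^q$ with $h_i\in\cO_{X,x}$, so that
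\begin{equation}                         \label{fi}
f_i\>\equiv\>h_i\prod_{j\in J}t_j^{a_{ij}}\mod(F^\times)^q\>.
\end{equation}
We call $(\eta_i,\xi_i):=(h_i(x),dh_i)\in\kappa(x)\oplus\Omega(x)$ the {\bf jet} of $\sigma_i$ at $x$. Set
$I=\{i\mid\eta_i=0\}$. We say that the tuple of jets is {\bf good} if $|I|+|J|\leq3$ and the $s-|J|$ vectors
\begin{equation}                         \label{vect}
\xi_i\quad(i\in I)\>,\qquad\sum_{i\notin I}e_i\,\frac{\xi_i}{\eta_i}\quad(e\in B_{I,J})
\end{equation}
span the quotient of $\Omega(x)$ by the $dt_j$, $j\in J$. This quotient has dimension $r-|J|$.

Assume that the tuple is good. The $h_i$ with $i\notin I$ are units. So by (\ref{fi}) and the surjectivity of
(\ref{onto}), $\Gamma$ contains a unit multiple of each $t_j$. Using (\ref{fi}) again, we see that it contains a unit
multiple of $h_i$ for each $i\in I$. It also contains $\prod_{i\notin I}h_i^{e_i}$ for each $e\in B_{I,J}$, where
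the $e_i$ are lifted to integers. Up to nonzero factors, the differentials of these elements in $\Omega(x)$ are the
$dt_j$ and the vectors (\ref{vect}). Hence these elements form a frame at $x$.

\pars
It remains to choose the $\sigma_i$ so that their jets are good at all $x\in X_0$. Take sections of $\cM_i$ that
define a closed immersion into a projective space over $\cO$, and multiply them by $1$, by $\pi$, and by lifts of a
$p$-basis of $k$. We obtain finitely many sections $\sigma_{i\mu}$. Their jets span $\kappa(x)\oplus\Omega(x)$ at
every $x\in X_0$. Indeed, this statement does not depend on the trivialization of $\cM_i$, so we may trivialize by
one of the homogeneous coordinates. Then one jet is $(1,0)$, and $\Omega(x)$ is spanned by the differentials of the
affine coordinates, of $\pi$, and of the lifted $p$-basis. We will take
\[
\sigma_i\>=\>\sum_\mu c_{i\mu}^p\,\sigma_{i\mu}\quad\mbox{ with } c_{i\mu}\in\cO\>.
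\]
Since $d(c_{i\mu}^p)=0$ in $\Omega(x)$, the jet of $\sigma_i$ is the linear combination of the jets of the
$\sigma_{i\mu}$ whose coefficients $\tau_{i\mu}\in k^p$ are the residues of the $c_{i\mu}^p$.

Let $P$ be the affine space over $k$ with coordinates $\tau_{i\mu}$. We partition $X_0$ into finitely many reduced
locally closed subschemes $S$ such that along each of them, $J$ is constant, the same $t_j$ and $\ell_0$ can be used,
and $\Omega_{X/\Z}|_S$ is free with a basis that contains the $dt_j$. Then $\dim S\leq3-|J|\leq2$. Forming linear
combinations of jets defines a surjective map of vector bundles over $S$,
\[
S\times P\>\to\>S\times\A^{s(r+1)}\>.
\]
The tuples that are not good form a constructible subset of $\A^{s(r+1)}$, and we claim that its codimension exceeds
$\dim S$. Those with $|I|+|J|>3$ form a set of codimension $4-|J|$. For fixed $\eta_1,\ldots,\eta_s$ with
$|I|+|J|\leq3$, the tuple of vectors (\ref{vect}) is a surjective linear function of $\xi_1,\ldots,\xi_s$, because
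$B_{I,J}$ is linearly independent modulo $p$. The condition that $s-|J|$ vectors fail to span a space of dimension
$r-|J|$ has codimension at least $s-r+1=3$. This proves the claim.

Hence the preimage of this subset in $S\times P$ has dimension less than $\dim P$, and its image in $P$ is not dense.
As $k^p$ is infinite, the points with coordinates in $k^p$ are dense in $P$. We choose one that avoids these images
for all $S$, and for which all $\eta_i$ are nonzero at some fixed point of $X_0$. The corresponding sections
$\sigma_i$ are nonzero and have good jets everywhere on $X_0$.
\end{proof}

%
%
\subsection{Classes that vanish at all points of the closed fibre}
\begin{proposition}                      \label{unram}
Take a regular model $Y$ of $F$ and $\beta\in\Br Y$ with $p\beta=0$. If $\beta$ vanishes in $\Br\kappa(y)$ for every
$y\in Y_0$, then the index of $\beta$ over $F$ divides $p$.
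\end{proposition}

We keep these assumptions for the next two lemmas, and use the notation of Section~\ref{secttw}. We fix an ample line
bundle $\cO_Y(1)$. Being a Cartier divisor on a regular scheme, $Y_0$ is a projective Gorenstein $k$-scheme of pure
dimension $2$. It need not be reduced, and we do not assume that $\beta$ vanishes on it. But a henselian local ring
has the same Brauer group as its residue field, so $\beta$ vanishes at all Nisnevich stalks of $Y_0$ and of its closed
subschemes.

\begin{lemma}                            \label{exist}
There is a twisted vector bundle $E$ on $Y_0$ of rank $N\equiv p\mod p^2$ whose determinant is liftable.
\end{lemma}
\begin{proof}
Choose a line bundle $\Lambda$ of weight $p$ on $\mathcal Y$. For $T$ \'etale over $Y_0$, let ${\bf K}_p(T)$ be the
union of the components of ${\bf K}(T)$ of constant rank $p$, and let ${\bf P}(T)$ be the groupoid of line bundles of
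weight $p$ over $T$. By part 1) of Theorem~\ref{nis}, the determinant is a map ${\bf K}_p\to{\bf P}$ of Nisnevich
sheaves of spaces on $Y_0$.

Consider its stalk at a henselian local ring $R$. There $\beta$ vanishes, so we are dealing with the ordinary
$K$-theory of $R$. Since $K_0(R)=\Z$, the stalk of ${\bf K}_p$ is connected, with fundamental group $K_1(R)$. The stalk
of ${\bf P}$ is the classifying space of $R^\times$, and $\det\colon K_1(R)\to R^\times$ is an isomorphism. Therefore
the homotopy fibre of ${\bf K}_p\to{\bf P}$ over $\Lambda$ has $1$-connected stalks. By part 2) of Theorem~\ref{nis} it
has a global section. Thus there are twisted vector bundles $E_1,E_2$ on $Y_0$ such that $[E_1]-[E_2]$ has rank $p$ and
determinant $\Lambda|_{Y_0}$.

For large $m$ there is a surjection $W(-m)^{\oplus b}|_{Y_0}\to E_2$, and we may assume that $p^2\mid b$. Let $E_3$ be
its kernel. Then $E=E_1\oplus E_3$ has rank $p+b\cdot\mbox{rk}\,W$, and its determinant is the restriction of
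$\Lambda\otimes(\det W(-m))^{b}$.
\end{proof}

The next lemma adapts the elementary transformations of \cite{dJ} to a nonreduced surface and to a rank that is
divisible by the characteristic.

\begin{lemma}                            \label{vanish}
There is a twisted vector bundle $E'$ on $Y_0$ of rank $N\equiv p\mod p^2$ such that $\det E'$ is liftable and
$H^2(Y_0,\fsl(E'))=0$.
\end{lemma}
\begin{proof}
Take $E$ as in Lemma~\ref{exist} and set $\cG=\fsl(E)$. Choose an effective Cartier divisor $C$ on $Y_0$, defined by a
section of a power of $\cO_Y(1)$, such that $H^2(Y_0,\cG(C))=0$. The twisted line bundles form a Nisnevich sheaf of
groupoids on $C$ with connected stalks. Since $\dim C=1$, part 2) of Theorem~\ref{nis} provides a twisted line bundle
$L$ on $C$. We will take $E'$ to be the kernel of a surjection
\[
\rho\colon\>E\>\to\>L(m)\>.
\]
Every such kernel is a twisted vector bundle of rank $N$, and $\det E'=(\det E)(-C)$ is liftable. From
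$E(-C)\subseteq E'\subseteq E$ we obtain that
\[
\cG(-C)\>\subseteq\>\fsl(E')\>\subseteq\>\cG(C)\>.
\]

Let $\omega$ be the dualizing line bundle of $Y_0$. The $k$-vector space $\Phi=\Hom(\cG(-C),\omega)$ has finite
dimension and does not depend on $m$ or $\rho$. We view its elements as maps $\cG(C)\to\omega(2C)$. By Serre duality,
$H^2(Y_0,\fsl(E'))$ is dual to
\begin{equation}                         \label{dual}
\{\varphi\in\Phi\mid\varphi(\fsl(E'))\subseteq\omega\}\>.
\end{equation}
We have to choose $\rho$ such that this space is zero.

\pars
Take a closed point $y\in C$. Let $R$ be the completion of $\cO_{Y_0,y}$, $\fm$ its maximal ideal, and $c\in R$ an
equation of $C$. The class $\beta$ vanishes over $R$, and we identify $E$ with $R^N$ and $\omega$ with $R$. Then
$\varphi\in\Phi$ takes the form $c^{-1}\psi_\varphi$, where $\psi_\varphi\colon\fsl_N(R)\to R$ is $R$-linear. The map
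$\varphi$ sends $\cG(C)$ into $\omega$ at $y$ if and only if $\psi_\varphi$ has values in $c^2R$.

If $\varphi\ne0$, then this fails for infinitely many $y$. Otherwise $\varphi$ would send $\cG(C)$ into $\omega$
outside of a finite set of closed points, and hence everywhere, since $Y_0$ has depth $2$ at these points. But
$\Hom(\cG(C),\omega)$ is dual to $H^2(Y_0,\cG(C))=0$.

The module $\fsl_N(R)$ is generated by the maps $u\otimes\lambda\colon z\mapsto\lambda(z)u$, where
$\lambda\colon R^N\to R$ is linear and onto, and $\lambda(u)=0$. Indeed, in terms of a basis $u_1,\ldots,u_N$ and its
dual basis, the maps $u_i\otimes u_j^*$ and $(u_i+u_j)\otimes(u_i^*-u_j^*)$ for $i\ne j$ already generate it. So if
$\psi_\varphi$ does not have values in $c^2R$, then by Krull's Intersection Theorem there are such $u$, $\lambda$ and
some $\nu\geq1$ for which $\varphi$ violates the condition
\begin{equation}                         \label{cond}
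\psi_\varphi(u\otimes\lambda)\>\in\>c^2R+\fm^\nu\>.
\end{equation}
This condition defines a $k$-subspace of $\Phi$. As $\Phi$ has finite dimension, and each nonzero $\varphi$ offers
infinitely many points to choose from, we can find finitely many {\it distinct} closed points $y\in C$, each equipped
with one triple $(u,\lambda,\nu)$, such that only $\varphi=0$ satisfies (\ref{cond}) at all of them.

\pars
Let $Z\subset C$ be the finite subscheme defined by the ideals $\fm^\nu$ at these points, with ideal sheaf
$\mathcal I_Z$. The ordinary vector bundle $\mathcal V=\mathcal Hom(E|_C,L(m))$ on $C$ has rank $N\geq2$. Choose $m$ so
large that $\mathcal I_Z\mathcal V$ is generated by global sections and $H^1(C,\mathcal I_Z\mathcal V)=0$, and trivialize
$L(m)$ over the completed local rings of $C$ at the points of $Z$. The sections of $\mathcal V$ that agree on $Z$ with the
chosen forms $\lambda$ make up a nonempty affine space. None of them vanishes at a point of $Z$. Vanishing at a given
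geometric point of $C\setminus Z$ is a condition of codimension $N>\dim C$. Since $k$ is infinite, one of these sections
vanishes nowhere. We take it as our surjection $\rho$.

Take $\varphi$ in (\ref{dual}) and one of the chosen points. Over $R$, the map $\rho$ is the reduction modulo $c$ of a
linear form $\lambda'\equiv\lambda\mod\fm^\nu$, so $E'=\{z\in R^N\mid\lambda'(z)\in cR\}$. Choose $u_0$ with
$\lambda'(u_0)=1$, and set $u'=u-\lambda'(u)u_0$. Then $\lambda'(u')=0$ and $u'\equiv u\mod\fm^\nu$. The map
$c^{-1}u'\otimes\lambda'$ has trace $0$ and sends $E'$ into $Ru'\subseteq E'$, so it lies in $\fsl(E')$. Hence
$\psi_\varphi(u'\otimes\lambda')\in c^2R$, which implies (\ref{cond}). This holds at all chosen points, and therefore
$\varphi=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{unram}]
Take $E'$ as in Lemma~\ref{vanish}, a line bundle $\Lambda'$ on $\mathcal Y$, and an isomorphism
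$\det E'\simeq\Lambda'|_{Y_0}$. Assume that $E'$ and this isomorphism have been lifted to $Y_j$. \'Etale locally they can
be lifted to $Y_{j+1}$. Any two such lifts are locally isomorphic, since the trace $\mathcal End(E')\to\cO_{Y_0}$ is onto.
The automorphisms of a lift that are trivial over $Y_j$ are the maps $1+\pi^{j+1}g$ with $g\in\fsl(E')$. So the obstruction
to a global lift lies in $H^2(Y_0,\fsl(E'))=0$.

We obtain a compatible system of twisted vector bundles of rank $N$ on the schemes $Y_j$. By Grothendieck's Existence
Theorem, applied to the corresponding $\cA$-modules, it comes from a twisted vector bundle of rank $N$ on $Y$. Hence the
index of $\beta$ divides $N$. As the index is a power of $p$ and $p^2\nmid N$, it divides $p$.
\end{proof}

%
%
\subsection{Proof of Theorems~\ref{MTpadic} and~\ref{MTsurf}}                              \label{sectpf2}
We begin with Theorem~\ref{MTsurf}. By Lemma~\ref{red}, it suffices to prove:
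\sn
{\it if {\rm (A)} holds and $\alpha\in\Br F$ has period $p$, then $\ind\alpha\mid p\,q^{n+5}$.}
\sn
Choose $X$ and $D$ according to Lemma~\ref{model}, and $f_1,\ldots,f_s$ according to Proposition~\ref{radicands}. Let $F'$
be obtained from $F$ by adjoining a $q$-th root of each $f_i$. It is a tower of Kummer extensions of degree $p$, and
$[F':F]$ divides $q^{n+5}$. Every element of $\Gamma$ has a $q$-th root in $F'$. By resolving the normalization of $X$ in
$F'$, we obtain a regular model $Y$ of $F'$ with a morphism to $X$.

Take any $y\in Y$. Its image in $X$ specializes to some $x\in X_0$, so $\cO_{X,x}\subseteq\cO_{Y,y}$. The group $\Gamma$
contains a frame at $x$, and since $\cO_{Y,y}$ is integrally closed, it contains $q$-th roots of the elements of this frame.
If $y\notin Y_0$, then part 1) of Proposition~\ref{local} shows that $\alpha_{F'}\in\Br\cO_{Y,y}$. If $y\in Y_0$, then part 2)
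shows that $\alpha$ vanishes over the quotient field of $\cO_{Y,y}^h$.

Applying this to the points of codimension $1$ and using purity (Section~\ref{sectmod}), we find that $\beta:=\alpha_{F'}$
lies in $\Br Y$. For every $y\in Y_0$, the ring $\cO_{Y,y}^h$ is regular, so its Brauer group embeds in that of its quotient
field. Hence $\beta$ vanishes over $\cO_{Y,y}^h$, and thus in $\Br\kappa(y)$. Proposition~\ref{unram}, applied to $F'$, now
shows that $\ind\alpha_{F'}\mid p$. By (\ref{deg}), $\ind\alpha\mid p\,q^{n+5}$, as required.

\parm
We turn to Theorem~\ref{MTpadic}, where $K$ is a finite extension of $\Q_p$ and $n=0$. The finite extensions of $F$ are again
function fields of surfaces over such fields. Period and index are multiplicative with respect to the primary decomposition of
a class. So in view of (\ref{tame}), it remains to bound the Brauer $p$-dimension. For odd $p$, it is at most $6$ by
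Theorem~\ref{MTsurf}.

For $p=2$, Theorem~\ref{MTsurf} gives the bound $12$, and the better bound $7$ follows from known results. By Merkurjev's
theorem, a class of period $2$ is the Clifford invariant of an anisotropic quadratic form of even dimension and trivial
discriminant. By \cite{Le}, anisotropic forms over $F$ and its finite extensions have dimension at most $16$. Hence the class is
a sum of at most $7$ quaternion classes, and its index divides $2^7$. The induction on the period at the end of the proof of
Lemma~\ref{red} finishes the proof.

\end{document}
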